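\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\F{\mathbb F}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\half{\tfrac12}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Non-Wieferich Primes for the Pell and Fibonacci Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that there are infinitely many non-Wieferich primes for the Pell sequence. Their lower density exceeds $1/14$, so $\Q(\sqrt2)$ is $p$-rational for a positive proportion of primes $p$. The same argument shows that more than $1/9$ of all primes are not Wall--Sun--Sun primes, improving Nishibuchi's bound of $4.07\%$.
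\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Pell numbers are given by $P_0=0$, $P_1=1$ and $P_{m+1}=2P_m+P_{m-1}$. Every odd prime $p$ divides $P_{p-(2/p)}$, and $p$ is called a {\em Pell--Wieferich prime} if $p^2$ divides it. The known examples are $13$, $31$ and $1546463$. In this paper, we prove that infinitely many primes are not of this kind. This was previously known under the $abc$ conjecture for number fields \cite{MR}, by an argument going back to Silverman \cite{Si}.

Unconditional results of this type are recent. Matsusaka \cite{Ma} introduced a determinant method for finite zeta values, and Bachmann \cite{Ba} used it to produce infinitely many non-Wieferich primes to base $2$. Ogarko \cite{Og} showed that these have lower density greater than $1/3$. Nishibuchi \cite{Ni} treated the Fibonacci numbers $F_m$, whose Wieferich primes are called {\em Wall--Sun--Sun primes}, and obtained a proportion of $4.07\%$. We follow the same method.

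The first step is to express $P_{p-(2/p)}/p$ modulo $p$ through a rational function $S_p$ over $\F_p$ of small degree (Section \ref{diffeq}). All the $S_p$ solve one difference equation defined over $\Q$. If $p$ is a Pell--Wieferich prime, this equation forces $S_p$, up to an additive constant, to interpolate a fixed table of rational numbers. The Loewner matrix of the table then has small rank modulo $p$, so a high power of $p$ divides its maximal minors.

This divisibility is too weak for the Pell sequence. For a matrix of size $n$, it contributes $\frac{18}7n^2$ to the logarithm of a minor even if every prime is Pell--Wieferich, while the denominators cost $\frac{11}3n^2$. The deficit is made up at the prime $2$. Ogarko observed that half of the rows of Bachmann's matrix vary $2$-adically analytically. Our difference equation is chosen so that both halves do. This contributes $(2\log2)n^2$, which is enough. We obtain

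\begin{theorem*}[Theorem \ref{pell}]
The primes $p$ with $p^2\nmid P_{p-(2/p)}$ have lower natural density greater than $1/14$ among the primes.
\end{theorem*}

We treat the Fibonacci sequence at the same time, and prove

\begin{theorem*}[Theorem \ref{fib}]
The primes $p$ with $p^2\nmid F_{p-(5/p)}$ have lower natural density greater than $1/9$ among the primes.
\end{theorem*}

The shape of the matrix is due to Bachmann, and the intervals used for the Fibonacci sequence appear in \cite{Ni}. We take three devices from \cite{Og}: the treatment of poles inside the interval of summation, the use of divided differences at $2$, and the summation over a geometric progression of scales. Nonvanishing is proved in \cite{Ba} by reduction modulo a Wieferich prime, and in \cite{Og} by a sign computation. We use instead a zero estimate for the difference equation (Proposition \ref{rank}), which holds in every size and for every initial value.

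As an application, $\Q(\sqrt2)$ is $p$-rational for more than $1/14$ of the primes (Corollary \ref{prat}). Gras \cite{Gr} conjectures that a number field is $p$-rational for all large $p$. We do not reach density one, and we do not treat other real quadratic fields.

\part{Background}

\section{Lucas Quotients and Harmonic Sums}\label{lucas}

In this section, we review the classical expression of the Pell and Fibonacci quotients as harmonic sums (cf. \cite{SS,Wi}).

\subsection{Notation}
Set $(N,\varepsilon)=(8,1+\sqrt2)$ in the {\em Pell case} and $(N,\varepsilon)=(5,\frac{1+\sqrt5}2)$ in the {\em Fibonacci case}. Let $\chi$ be the even quadratic character of conductor $N$. Then
$$U_m=\big(\varepsilon^m-(-\varepsilon)^{-m}\big)/\sqrt N$$
equals $P_m$ or $F_m$ respectively. For a prime $p>5$, define the {\em Lucas quotient}
$$Q_p:=\chi(p)\,U_{p-\chi(p)}/p\in\F_p .$$
For rational $x\in[0,1]$ with denominator prime to $p$, let $H(x)=\sum_{0<k<xp}1/k\in\F_p$. Thus $H(0)=H(1)=0$ and $H(1-x)=H(x)$. Splitting $H(2x)$ into its even terms $k=2m$ and its odd terms $k=p-2m$ gives
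\begin{equation}\label{dup}
H(\half-x)=2H(2x)-H(x)+H(\half),\qquad 0<x<\half .
\end{equation}

\subsection{The congruence}
Put $\Lambda_p=H(\frac38)-H(\frac18)$ in the Pell case and $\Lambda_p=H(\frac25)-H(\frac15)$ in the Fibonacci case.

\begin{lemma}\label{quot}
For $p>5$, we have $Q_p=2\chi(p)\Lambda_p/N$.
\end{lemma}
\begin{proof}
Let $\zeta=e^{2\pi i/N}$ and work in $\Z[\zeta]\otimes\Z_p$. If $\xi\ne1$ is a power of $\zeta$, then
$$(1-\xi)^p\equiv1-\xi^p-p\sum_{0<k<p}\xi^k/k\pmod{p^2}.$$
Each $k$ is uniquely of the form $Nm-jp$ with $0\le j<N$ and $jp/N<m<(j+1)p/N$. Grouping the terms by $j$ and summing by parts, we get
$$\frac{(1-\xi)^p}{1-\xi^p}\equiv1+\frac pN\sum_{j=1}^{N-1}\xi^{-jp}H(j/N)\pmod{p^2}.$$
In both cases $\varepsilon^2=\prod_{a\in(\Z/N)^\times}(1-\zeta^a)^{-\chi(a)}$. Take $\xi=\zeta^a$, raise to the power $-\chi(a)$, and multiply over $a$. With $m=p-\chi(p)$, evaluation of the Gauss sum gives
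$$\varepsilon^{2m}\equiv1-\frac{p\chi(p)}{\sqrt N}\sum_j\chi(j)H(j/N)=1+\frac{2p\chi(p)\Lambda_p}{\sqrt N}\pmod{p^2}.$$
Since $m$ is even, the left side is $1+\varepsilon^m\sqrt N\,U_m$. The lemma follows from $\varepsilon^m\equiv\chi(p)\pmod p$.
\end{proof}

\section{A Difference Equation and its Solutions Modulo $p$}\label{diffeq}

\subsection{The equation}
Define $A,B,x_A,x_B$ by the following table.
$$
\begin{array}{l|cc|ccc}
 &A&B&x_B&x_A\text{ if }\chi(p)=1&x_A\text{ if }\chi(p)=-1\\ \hline
\text{Pell}&3/8&1/4&1/4&1/8&3/8\\
\text{Fibonacci}&1/10&1/6&1/3&2/5&1/5
\end{array}
$$
The odd rational function
$$\rho(w):=\frac{2w}{w^2-B^2}-\frac{2w}{w^2-A^2}$$
has residue $1$ at $\pm B$ and residue $-1$ at $\pm A$. We study the equation
\begin{equation}\label{eq}
S(w+\half)-S(w-\half)=\rho(w).
\end{equation}

\begin{lemma}\label{nosol}
Equation \eqref{eq} has no solution in $\Q(w)$.
\end{lemma}
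\begin{proof}
For a rational function $S$, the residues of the left side at the points of $A+\Z$ sum to $0$. Those of $\rho$ sum to $-1$.
\end{proof}

\subsection{The solution $S_p$}\label{Sp}
From now on $p$ is large. Write $y(x)=\lfloor xp\rfloor+\half$ and $\eta(x)=y(x)-xp$, so that $y(x)\equiv\eta(x)\pmod p$. The table is arranged so that
$$|\eta(x_A)|=A,\qquad|\eta(x_B)|=B.$$
Let $\alpha<\beta$ be the numbers $x_A,x_B$ in increasing order, and let $\sigma$ be the sign of $x_B-x_A$. Denote by $T_p$ the set of integers between $y(\alpha)$ and $y(\beta)$. It has $(\beta-\alpha)p+O(1)$ elements. Define
$$S_p(u):=\sigma\sum_{t\in T_p}\Big(\frac1{t+u}+\frac1{t-u}\Big)=\sigma\sum_{t\in T_p}\frac{2t}{t^2-u^2}\in\F_p(u).$$

\begin{proposition}\label{sol}
The function $S_p$ is an even solution of \eqref{eq} over $\F_p$. The number $z_p:=S_p(\half)-S_p(0)$ equals $\frac43-8Q_p$ in the Pell case and $-4+10Q_p$ in the Fibonacci case.
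\end{proposition}
\begin{proof}
The difference $S_p(w+\half)-S_p(w-\half)$ telescopes to
$$\frac{2w}{w^2-y(x_B)^2}-\frac{2w}{w^2-y(x_A)^2}=\rho(w).$$
Clearly $S_p(0)=2H(x_B)-2H(x_A)$. To compute $S_p(\half)$, put $J(k)=2\sum_{j\le k}1/j-1/k$. With $k=\frac{p+1}2-t$, we have
$$\frac1{t-\half}+\frac1{t+\half}=-\frac1k-\frac1{k-1}=J(k-1)-J(k).$$
Hence $S_p(\half)=J(k(x_B))-J(k(x_A))$, where $k(x)=\frac p2-y(x)=(\half-x)p-\eta(x)$. The integer $k(x)$ is the floor of $(\half-x)p$ if $\eta(x)>0$, and its ceiling otherwise. In either case $J(k(x))=2H(\half-x)+1/|\eta(x)|$. Therefore
$$z_p=\frac1B-\frac1A+2D(x_B)-2D(x_A),\qquad D(x):=H(\half-x)-H(x).$$
In the Pell case, $D(x_B)=0$ and $D(x_A)=\chi(p)\Lambda_p$. In the Fibonacci case, \eqref{dup} gives $D(x_B)=H(\half)$ and $D(x_A)=H(\half)-2\chi(p)\Lambda_p$. Now apply Lemma \ref{quot}.
\end{proof}

\begin{example}{\bf The prime $13$.}
In the Pell case, $T_{13}=\{4\}$ and $\sigma=-1$. So $z_{13}=-\frac{32}{63}+\frac12\equiv\frac43\pmod{13}$, in agreement with $P_{14}=80782=13^2\cdot478$.
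\end{example}

\part{Determinants Attached to the Difference Equation}

Throughout this part we fix $c\in\Q$, on which implied constants may depend. We write $v_p$ for the $p$-adic valuation and $x_+=\max(x,0)$.

\section{The Loewner Matrix}\label{matrix}

\subsection{Definition}
As $\rho$ is odd and has no pole in $\half\Z$, there are unique functions $g,h:\half\Z\to\Q$, with $g$ even and $h$ odd, such that $g(0)=0$, $g(\half)=c$, and
\begin{equation}\label{gh}
g(w+\half)-g(w-\half)=\rho(w),\qquad h(w+\half)-h(w-\half)=\rho'(w)
\end{equation}
for all $w\in\half\Z$. They play the roles of the values and the derivatives of an even solution of \eqref{eq}.

\begin{definition}
The {\em nodes} are the numbers $0,\half,1,\dots,\frac n2$. They fall into two {\em classes} modulo $\Z$. The matrix $L_n$ has a row for each node $u$ and a column for each node $v\ne0$. Its entries are
$$L_{uv}=\frac{g(u)-g(v)}{u^2-v^2}\quad(u\ne v),\qquad L_{vv}=\frac{h(v)}{2v}.$$
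\end{definition}

Since $\rho$ and $\rho'$ are $O(|w|^{-3})$ at infinity, $g$ and $h$ are bounded. At a node they are, apart from constants, sums of terms $\pm(w-\eta)^{-1}$ and $\pm(w-\eta)^{-2}$ respectively. Here $\eta\in\{\pm A,\pm B\}$, and $120(w-\eta)$ is a nonzero integer of absolute value at most $60n$. It follows that
\begin{equation}\label{crude}
|L_{uv}|=O(1),\qquad|L_{uv}|_p=O(n^3)\ \text{ uniformly in the prime }p.
\end{equation}

\subsection{A zero estimate}

\begin{proposition}\label{rank}
The matrix $L_n$ has rank $n$ for every $n\ge1$.
\end{proposition}
\begin{proof}
Suppose that $L_n\lambda=0$ with $0\ne\lambda\in\Q^n$. Put $\Pi(y)=\prod_{v\ne0}(y-v^2)$, and
$$V(y)=\Pi(y)\sum_v\frac{\lambda_v}{y-v^2},\qquad X(y)=\Pi(y)\sum_v\frac{\lambda_vg(v)}{y-v^2}.$$
These are polynomials of degree at most $n-1$, and $V\ne0$.

For a node $u\ne0$, let $\ell(y)=g(u)+L_{uu}(y-u^2)$. The function $(\ell V-X)/\Pi$ is regular at $u^2$, with value $\sum_vL_{uv}\lambda_v=0$. So $\ell V-X$ has a double zero at $u^2$. The row $u=0$ gives $X(0)=g(0)V(0)$. Using parity, we conclude that
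\begin{equation}\label{interp}
X\big((u+s)^2\big)\equiv\big(g(u)+h(u)s\big)\,V\big((u+s)^2\big)\pmod{s^2}
\end{equation}
for all $u\in\half\Z$ with $|u|\le n/2$.

Write $X_\pm=X((w\pm\half)^2)$, and define $V_\pm$ similarly. Consider the polynomial
$$\Xi(w)=(w^2-A^2)(w^2-B^2)\big(X_+V_--X_-V_+-\rho(w)V_+V_-\big).$$
The quotient $(X(y)V(y')-X(y')V(y))/(y-y')$ has degree at most $n-2$ in each variable. Thus $X_+V_--X_-V_+$ has degree at most $4n-7$ in $w$. The same bound holds for $\rho V_+V_-$, so $\deg\Xi\le4n-3$.

By \eqref{gh} and \eqref{interp}, $\Xi$ has a double zero at each of the $2n-1$ points $w\in\half\Z$ with $|w|\le(n-1)/2$. Hence $\Xi=0$. Then $X(w^2)/V(w^2)$ solves \eqref{eq}, which contradicts Lemma \ref{nosol}.
\end{proof}

We fix a nonzero $n\times n$ minor $\delta_n$ of $L_n$.

\section{Valuations of the Minor $\delta_n$}\label{val}

\subsection{Large primes}
For $\alpha,\beta$ as in Section \ref{Sp} and $x\ge0$, define
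\begin{align*}
E(x)&=2-\min\big(1,(x-1)_+,2\alpha x\big)-\min\big(1,(x-1)_+,(1-2\beta)x\big),\\
G(x)&=\Big(\min\big(1,\tfrac x2,2\beta x\big)+\min\big(1,\tfrac x2,(1-2\alpha)x\big)-1-(\beta-\alpha)x\Big)_+,\\
W(x)&=\min\big(G(x),\,2\alpha x,\,(1-2\beta)x\big).
\end{align*}
These functions are continuous and vanish for $x\ge15$. They depend on $p$ only through $\chi(p)$, which we record as a subscript $\pm$ when necessary.

\begin{proposition}\label{odd}
Suppose that $n$ is large and $p^2>60n$. Put $x=p/n$. Then
$$v_p(\delta_n)\ge n\big(G(x)-E(x)\big)-O(1+n/p)\qquad\text{if }z_p=c\text{ in }\F_p.$$
If $z_p\ne c$, the same bound holds with $G-W$ in place of $G$. For $p>16n$, we have $v_p(\delta_n)\ge0$.
\end{proposition}
\begin{proof}
As $n$ is large, $c$ is $p$-integral, and $\pm A,\pm B$ are distinct and nonzero modulo $p$. The condition $p^2>60n$ gives $v_p(g(u))\ge-1$ and $v_p(h(u))\ge-2$ at every node.

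The value $g(u)$ involves $\rho(w)$ for $0<w<u$ with $w\in u+\half+\Z$. Such a term fails to be $p$-integral exactly when $w\equiv\pm y(\alpha)$ or $w\equiv\pm y(\beta)$ modulo $p$. Let $d<d'$ be the two smallest positive $w\in u+\half+\Z$ with this property. Then
$$(d,d')=\begin{cases}\big(y(\alpha),\,y(\beta)\big)&u\in\Z,\\ \big(\frac p2-y(\beta),\,\frac p2-y(\alpha)\big)&u\notin\Z.\end{cases}$$
Call a node $u>0$ {\em regular} if $u<d$, and {\em resonant} if $d<u<d'$. Call it {\em free} if it is regular and $2u+n<p$. For $p>16n$ all nonzero nodes are free and $L_n$ is $p$-integral. This proves the last assertion.

\smallskip
\noindent{\em Denominators.}
Set $e(u)=0$ if $u$ is free, $e(u)=2$ if $p\mid2u$, and $e(u)=1$ otherwise. We claim that $M=(p^{e(u)+e(v)}L_{uv})$ is $p$-integral. If $u$ is free, then $g(u)$ and $h(u)$ are integral, while $2u$ and all the $u^2-v^2$ with $v\ne u$ are units. This covers the entries with a free index. Any other entry has valuation at least $-2$, unless $p$ divides both $2u$ and $2v$, when it has valuation at least $-3$. The claim follows.

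The number of nodes that are not free is $\frac n2E(x)+O(1)$. An integral $n\times n$ matrix of rank $r$ modulo $p$ has determinant divisible by $p^{n-r}$. Therefore
\begin{equation}\label{smith}
v_p(\delta_n)\ge n-\operatorname{rank}(M\bmod p)-nE(x)-O(1+n/p).
\end{equation}

\smallskip
\noindent{\em A block of small rank.}
Let $\cR$ be the set of regular or resonant nodes with $u<p/4$. Their squares are distinct and nonzero modulo $p$. If $u\in\cR$ is resonant, then
$$g(u)\equiv\frac{s_u}{\pi_u},\qquad h(u)\equiv-\frac{s_u}{\pi_u^2}\pmod{\Z_p}.$$
Here $\pi_u=d-\eta$, where $\eta$ is the pole of $\rho$ congruent to $d$, and $s_u$ is the residue of $\rho$ at $\eta$. We have $v_p(\pi_u)=1$. Put $t(u)=u$ if $u\in\Z$, and $t(u)=\frac p2-u$ otherwise. Then $t(u)\in T_p$, and distinct resonant nodes of $\cR$ have distinct $t(u)$. The residue $s_u$ is $-\sigma$ for $u\in\Z$ and $\sigma$ otherwise. In both cases
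\begin{equation}\label{sign}
t(u)\equiv-\sigma s_uu\pmod p.
\end{equation}

Take the $\cR\times\cR$ block of $L_n$, and multiply the row and the column of each resonant node $u$ by $\pi_u$. The result is integral. Let $M'$ be its reduction modulo $p$. The corresponding block of $M$ is obtained by further integral scalings, so its rank modulo $p$ is at most that of $M'$. For resonant $u$, we have
$$M'_{uu}=-\frac{s_u}{2u},\qquad M'_{uv}=\frac{s_u}{u^2-v^2}\ \ (v\text{ regular}),\qquad M'_{uv}=0\ \ (v\ne u\text{ resonant}).$$

Suppose that $z_p=c$. The function $S_p$ has no pole at a regular node. By Proposition \ref{sol} and \eqref{gh}, we have $g(u)=S_p(u)-S_p(0)$ and $h(u)=S_p'(u)$ in $\F_p$ at all regular nodes. Hence for regular $u,v\in\cR$, equal or not,
$$M'_{uv}=\sigma\sum_{t\in T_p}\frac{2t}{(t^2-u^2)(t^2-v^2)}.$$
For $t\in T_p$, define $b_t\in\F_p^{\cR}$ as follows. At a regular node, $b_t(u)=1/(t^2-u^2)$. At a resonant node, $b_t(u)=\sigma s_u/(2t)$ if $t=t(u)$, and $b_t(u)=0$ otherwise. The formulas above and \eqref{sign} give
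$$M'=\sigma\sum_{t\in T_p}2t\,b_tb_t^{\mathsf T}.$$
Thus $M'$ has rank at most $|T_p|$.

If $z_p\ne c$, this formula fails only at the entries joining regular nodes of different classes. The two classes contain at most $\alpha p+1$ and $(\half-\beta)p+1$ regular nodes. So the rank of $M'$ is at most $|T_p|+\min(2\alpha,1-2\beta)p+2$.

\smallskip
\noindent{\em Conclusion.}
Restoring the other rows and columns raises the rank by at most $2(n-|\cR|)+1$. Moreover,
$$2|\cR|=n\min\big(1,\tfrac x2,2\beta x\big)+n\min\big(1,\tfrac x2,(1-2\alpha)x\big)+O(1).$$
The number $n-\operatorname{rank}(M\bmod p)$ is nonnegative. It is therefore at least $nG(x)-O(1)$ if $z_p=c$, and at least $n(G(x)-W(x))-O(1)$ in general. Now apply \eqref{smith}.
\end{proof}

\subsection{The prime $2$}
In this subsection $|\cdot|$ is the $2$-adic absolute value. For $u_0\in\{0,\half\}$, call the class $u_0+\Z$ {\em remote} if $|u_0+\half-\eta|\ge2$ for every pole $\eta$ of $\rho$. Let $\kappa$ be the number of remote classes. In the Pell case $\kappa=2$. In the Fibonacci case only $\half+\Z$ is remote, so $\kappa=1$.

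For $u\in u_0+\Z$, put $Y(u)=u^2-u_0^2\in\Z$.

\begin{lemma}\label{analytic}
For each remote class there is $\Phi\in\Q_2[[Y]]$, convergent for $|Y|<4$, such that $g(u)=\Phi(Y(u))$ and $h(u)=2u\,\Phi'(Y(u))$ on that class.
\end{lemma}
\begin{proof}
We have $\rho(u_0+\half+s)=\sum_jr_js^j$ with $|r_j|\le2^{-j}$. Let $f_j$ be the polynomial of degree $j+1$ with $f_j(s+1)-f_j(s)=s^j$ and $f_j(0)=0$. By the von Staudt--Clausen theorem, its coefficients have absolute value at most $2(j+1)$. Thus
$$\Gamma(u_0+s):=g(u_0)+\sum_jr_jf_j(s)$$
is analytic on the disc $|s|<2$, and it solves \eqref{eq} there.

This disc is stable under $u\mapsto-u$. Since $\rho$ is odd, the function $\Gamma(u)-\Gamma(-u)$ has period $1$. It takes one value at infinitely many points of $u_0+\Z_2$, so it is constant. Being odd, it vanishes. Hence $\Gamma$ and $\Gamma'$ satisfy the conditions that determine $g$ and $h$ on $u_0+\Z$.

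Finally, $Y=s^2+2u_0s$. Each $s^j$ has the form $a(Y)+s\,b(Y)$, where $a,b\in\Z[Y]$ have degree at most $j/2$. So $\Gamma=\Phi(Y)+s\Psi(Y)$, with $\Phi$ and $\Psi$ convergent for $|Y|<4$. Invariance under $s\mapsto-2u_0-s$ forces $\Psi=0$.
\end{proof}

\begin{proposition}\label{two}
We have $v_2(\delta_n)\ge(\kappa-o(1))n^2$.
\end{proposition}
\begin{proof}
Fix $R\in(1,4)$. If $u$ and $v$ lie in the same remote class, then $L_{uv}$ is the value at $(Y(u),Y(v))$ of the power series $(\Phi(Y)-\Phi(Y'))/(Y-Y')$. This includes the case $u=v$.

If they lie in different classes, then $u^2-v^2=\pm\frac14+Y(u)-Y(v)$, and $\pm\frac14+Y-Y'$ is invertible on the polydisc of radius $R$. So $L_{uv}$ is a power series in those of $Y(u),Y(v)$ whose class is remote, the other index (if any) being held fixed. All these series have Gauss norm $O_R(n^3)$ at radius $R$. By \eqref{crude}, the remaining entries are $O(n^3)$.

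In the matrix of $\delta_n$, replace the rows of each remote class by their successive divided differences with respect to $Y$. Do the same for the columns. The divided difference of order $i$ of $Y^j$ at integer points vanishes for $j<i$, and is an integer otherwise. So an entry whose row and column have orders $i$ and $i'$ is $O_R(n^3R^{-i-i'})$. Here unchanged rows and columns have order $0$. Each class has $n/2+O(1)$ rows and columns. The new determinant therefore has valuation at least
$$\tfrac14\kappa n^2\log_2R-O_R(n\log n).$$

To recover $\delta_n$, we multiply by $2\kappa$ Vandermonde determinants. For $m$ consecutive nodes $u_1<\dots<u_m$ of one class, the integer $\prod_{k<l}(u_l-u_k)(u_l+u_k)$ is divisible by $\prod_{l\le m}(l-1)!^2$. Its valuation is thus at least $m^2-O(m\log m)$. Omitting one node changes the valuation by $O(n\log n)$. Hence
$$v_2(\delta_n)\ge\kappa n^2\big(\tfrac14\log_2R+\tfrac12\big)-O_R(n\log n).$$
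Now let $R$ tend to $4$.
\end{proof}

\section{The Main Inequality}

Let $\cN_c$ be the set of large primes $p$ with $z_p\ne c$. Define
$$\Delta:=\kappa\log2+\frac12\sum_\pm\int_0^\infty\big(G_\pm(x)-E_\pm(x)\big)\,dx .$$

\begin{theorem}\label{main}
As the real number $n$ tends to infinity,
$$\sum_{p\in\cN_c}W_{\chi(p)}(p/n)\log p\ge(\Delta-o(1))\,n.$$
\end{theorem}
\begin{proof}
The functions $W_\pm$ are Lipschitz and compactly supported, so we may assume that $n$ is an integer. Since $\delta_n\ne0$, the first bound in \eqref{crude} gives
$$\sum_pv_p(\delta_n)\log p=\log|\delta_n|\le O(n\log n).$$
By the second bound, the odd primes with $p^2\le60n$ contribute at least $-O(n^{3/2}\log n)$ to the left side. Apply Proposition \ref{two} at $p=2$ and Proposition \ref{odd} at the remaining primes. The error terms of the latter sum to $O(n\log n)$ over $p\le16n$. After division by $n$, we obtain
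$$\kappa n\log2+\sum_p(G-E)_{\chi(p)}(p/n)\log p-\sum_{p\in\cN_c}W_{\chi(p)}(p/n)\log p\le o(n).$$
By the prime number theorem for progressions modulo $N$, the first two terms add up to $(\Delta+o(1))n$.
\end{proof}

To evaluate $\Delta$, we integrate $E$ by horizontal slices. This gives $\int_0^\infty E=K(2\alpha)+K(1-2\beta)$, where
\begin{equation}\label{K}
K(\lambda)=\int_0^1\max\Big(1+s,\frac s\lambda\Big)ds=
\begin{cases}\dfrac1{2\lambda}+\dfrac\lambda{2(1-\lambda)}&\lambda\le\half,\\[2mm] 3/2&\lambda\ge\half.\end{cases}
\end{equation}

\part{Applications to Lucas Sequences}

In this part, we deduce the density bounds from Theorem \ref{main}. Given $r\in\Q$, choose $c=\frac43-8r$ in the Pell case and $c=-4+10r$ in the Fibonacci case. By Proposition \ref{sol}, $\cN_c$ consists of the primes with $Q_p\not\equiv r\pmod p$, up to a finite set. Put
$$\theta(X)=\sum_{p\in\cN_c,\ p\le X}\log p.$$
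By the prime number theorem, the lower natural density of $\cN_c$ is at least $\liminf\theta(X)/X$.

\section{The Pell Sequence}

\begin{theorem}\label{pell}
For every $r\in\Q$, the primes $p$ with
$$\Big(\frac2p\Big)\frac{P_{p-(2/p)}}p\not\equiv r\pmod p$$
have lower natural density at least $\frac12\log2-\frac{23}{84}=0.0727\ldots>\frac1{14}$.
\end{theorem}
\begin{proof}
Here $(\alpha,\beta)$ is $(\frac18,\frac14)$ or $(\frac14,\frac38)$. Both choices give
$$G(x)=\min\big(\tfrac78x-1,\,1-\tfrac18x\big)_+,\qquad W(x)=\min\big(G(x),\tfrac14x\big).$$
The graph of $G$ is a triangle with base $[\frac87,8]$ and height $\frac34$, so $\int G=\frac{18}7$. By \eqref{K}, $\int E=\frac{13}6+\frac32=\frac{11}3$. Since $\kappa=2$,
$$\Delta=2\log2-\tfrac{23}{21}=0.2910\ldots$$

We claim that $\sum_{k\ge0}W(4^kx)\le\frac23$ for all $x>0$. The maximum of $W$ is $W(\frac83)=\frac23$, and at most two terms of the sum are nonzero. If two are, they are $W(s)$ and $W(4s)$ with $\frac87<s<2$. Then
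$$W(s)+W(4s)\le\min\big(\tfrac78s-1,\tfrac14s\big)+1-\tfrac12s=\min\big(\tfrac38s,1-\tfrac14s\big)\le\tfrac35.$$
This proves the claim.

Add the inequalities of Theorem \ref{main} at the scales $n/4^k$ for $0\le k\le k_0$. Only primes $p\le8n$ occur. Letting first $n$ and then $k_0$ tend to infinity, we get $\frac23\liminf\theta(8n)/n\ge\frac43\Delta$. Thus $\liminf\theta(X)/X\ge\Delta/4$.
\end{proof}

A number field is {\em $p$-rational} if the Galois group of its maximal pro-$p$ extension unramified outside $p$ is a free pro-$p$ group. For a real quadratic field and an unramified prime $p\ge5$, this holds if and only if $p$ does not divide the class number and the fundamental unit is not a $p$-th power in the completions above $p$ \cite[Prop.~4.1]{Gb}.

\begin{corollary}\label{prat}
The field $\Q(\sqrt2)$ is $p$-rational for a set of primes of lower natural density greater than $1/14$.
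\end{corollary}
\begin{proof}
The class number is $1$, and $\varepsilon$ is the fundamental unit. With $m=p-\chi(p)$, we have $\varepsilon^{2m}-1=\varepsilon^m\sqrt8\,P_m$. If $p^2\nmid P_m$, this has valuation exactly $1$ at each prime above $p$. Then $\varepsilon^{2m}$, and hence $\varepsilon$, is not a local $p$-th power. Now use Theorem \ref{pell} with $r=0$.
\end{proof}

\begin{remark}
Both remote classes are needed. With $\kappa=1$, the constant $\Delta$ would be $\log2-\frac{23}{21}<0$.
\end{remark}

\section{The Fibonacci Sequence}

\begin{theorem}\label{fib}
For every $r\in\Q$, the primes $p$ with
$$\Big(\frac5p\Big)\frac{F_{p-(5/p)}}p\not\equiv r\pmod p$$
have lower natural density greater than $0.1135>\frac19$.
\end{theorem}
\begin{proof}
For $\chi(p)=1$, we have $(\alpha,\beta)=(\frac13,\frac25)$, and
$$G_+(x)=\min\big(\tfrac{23}{30}x-1,\,\tfrac4{15}x,\,1-\tfrac1{15}x\big)_+,\qquad W_+(x)=\min\big(G_+(x),\tfrac15x\big).$$
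The slope of $G_+$ changes at $\frac{30}{23}$, $2$, $3$ and $15$. Hence
$$\int G_+=\tfrac{64}{345}+\tfrac23+\tfrac{24}5=\tfrac{130}{23},\qquad\int E_+=\tfrac32+\tfrac{21}8=\tfrac{33}8.$$
For $\chi(p)=-1$, we have $(\alpha,\beta)=(\frac15,\frac13)$, and
$$G_-(x)=\min\big(\tfrac{13}{15}x-1,\,1-\tfrac2{15}x\big)_+,\qquad W_-(x)=\min\big(G_-(x),\tfrac13x\big).$$
The graph of $G_-$ is a triangle with base $[\frac{15}{13},\frac{15}2]$ and height $\frac{11}{15}$. Hence
$$\int G_-=\tfrac{121}{52},\qquad\int E_-=\tfrac{19}{12}+\tfrac74=\tfrac{10}3.$$
Since $\kappa=1$,
$$\Delta=\log2+\tfrac12\big(\tfrac{130}{23}+\tfrac{121}{52}-\tfrac{33}8-\tfrac{10}3\big)>0.9535.$$

We claim that $\sum_{k\ge0}W_\pm(5^kx)\le\frac{13}{17}$ for all $x>0$. The maxima of $W_+$ and $W_-$ are $\frac34$ and $\frac57$, and at most two terms are nonzero. For $\frac{30}{23}<s<3$,
$$W_+(s)+W_+(5s)\le\min\big(\tfrac{13}{30}s,\,1-\tfrac2{15}s\big)\le\tfrac{13}{17}.$$
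For $\frac{15}{13}<s<\frac32$, we have $W_-(s)+W_-(5s)\le s/5<\frac3{10}$. This proves the claim.

Add the inequalities of Theorem \ref{main} at the scales $n/5^k$ for $0\le k\le k_0$. A prime $p>12n$ occurs only for $k=0$ and $\chi(p)=1$. Together, such primes contribute at most
$$\frac n2\int_{12}^{15}\Big(1-\frac x{15}\Big)dx+o(n)=\frac3{20}n+o(n).$$
Passing to the limit as before, we get
$$\liminf_{X\to\infty}\frac{\theta(X)}X\ge\frac1{12}\cdot\frac{17}{13}\Big(\frac54\Delta-\frac3{20}\Big)>0.1135 .$$
\end{proof}

\end{document}
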